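\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,enumitem,geometry}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theo}{Theorem}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{corol}[theo]{Corollary}
\newtheorem*{theoA}{Theorem A}
\newtheorem*{theoB}{Theorem B}
\newtheorem*{theoC}{Theorem C}
\theoremstyle{remark}
\newtheorem{rks}[theo]{Remarks}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}

\newcommand{\Ql}{\overline{\mathbb Q}_{\ell}}
\newcommand{\rH}{\mathrm H}
\newcommand{\cH}{\mathcal H}
\newcommand{\cA}{\mathcal A}
\newcommand{\cI}{\mathcal I}
\newcommand{\cK}{\mathcal K}
\newcommand{\cP}{\mathcal P}
\newcommand{\cY}{\mathcal Y}
\newcommand{\Fl}{\mathrm{Fl}}
\newcommand{\Fr}{\mathrm{Fr}}
\newcommand{\inv}{\mathrm{inv}}
\newcommand{\Ext}{\mathrm{Ext}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\cind}{\operatorname{c-Ind}}
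\newcommand{\tmax}{\theta_{\max}}

\title{Purity of basic affine Deligne-Lusztig varieties and cohomology of the supersingular locus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{center}
\parbox{14cm}{\small
\textbf{Abstract} : \it We prove that the $\ell$-adic homology of every closed basic affine Deligne-Lusztig variety, with coefficients in the intersection complex of the Schubert variety, is pure. The reductive group, the local field and the parahoric level are arbitrary. In particular, the cohomology of a basic Rapoport-Zink space is pure at hyperspecial level. We deduce a decomposition, in terms of automorphic representations, of each individual cohomology group of the basic locus of a Shimura variety of Hodge type with good reduction. For $\mathrm{GU}(1,n-1)$ at an inert or ramified prime, and for all $n$, we determine the homology of the Rapoport-Zink space explicitly and derive the cohomology of the supersingular locus. This was previously known only for small $n$.}
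\end{center}

\tableofcontents

\vspace{1cm}

\textbf{\textsc{Introduction:}} The basic locus is the closed Newton stratum in the special fiber of a Shimura variety. In the Siegel case, and in the unitary cases considered below, it is the supersingular locus. It is uniformized by an affine Deligne-Lusztig variety $X$ carrying an action of a $p$-adic group, so its cohomology should combine Deligne-Lusztig theory with automorphic forms. To make this precise in each degree, one has to understand the homology of $X$. The top degree is governed by the irreducible components, which are described in \cite{XZ}, \cite{ZZ} and \cite{Nie}. The alternating sum of the cohomology groups of the basic locus can be reached by the trace formula, as in \cite{Kret}. For unramified groups, the equivalence of \cite{Zhu25} translates the problem into one about complexes of coherent sheaves on a stack of Langlands parameters. However, few individual groups are known outside the Lubin-Tate and Drinfeld cases \cite{Boy}.

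For $\mathrm{GU}(1,n-1)$, the variety $X$ has a Bruhat-Tits stratification \cite{VW}, \cite{RTW}. Muller computed the cohomology of the closed strata at an inert prime \cite{M1} and at a ramified prime \cite{M4}. He found it to be pure, even though the strata are singular in the ramified case. Gluing them by a \v Cech spectral sequence, he obtained part of the cohomology of the Rapoport-Zink space, and the cohomology of the supersingular locus for small $n$ \cite{M2}, \cite{M3} (namely $n=3,4$ at an inert prime). In this paper we show that purity survives the gluing. In fact it holds for every group, whether or not a Bruhat-Tits stratification exists. We then use it to treat $\mathrm{GU}(1,n-1)$ for all $n$.

Let $G$ be a connected reductive group over a non-archimedean local field $F$, let $\cK$ be a parahoric subgroup and let $b\in G(\breve F)$ be basic, with $\sigma$-centralizer $J$. A relative position $w$ defines the closed affine Deligne-Lusztig variety
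$$X_{\leq w}=\{y\in G(\breve F)/\cK \,|\, \inv(y,b\sigma(y))\leq w\}.$$
In general it is singular and has infinitely many irreducible components. It has a Frobenius endomorphism $\Fr$, relative to a finite field $\mathbb F_Q$, which commutes with $J$. The intersection complex of the Schubert variety of $w$ induces a complex $\cA_w$ on $X_{\leq w}$. It is the constant sheaf $\Ql$ when $\cK$ is hyperspecial and $w$ is minuscule. The homology is the limit of the duals of the cohomology groups of the projective subvarieties.

\begin{theoA}
For all $i$, the space $\rH_i(X_{\leq w},\cA_w)$ is a finitely generated smooth representation of $J$, and it is pure of weight $-i$. More precisely, some power $\Fr^N$ acts on it as the scalar $Q^{-Ni/2}$.
\end{theoA}

We also compute, in each degree, the parahoric restrictions of these representations in terms of Kazhdan-Lusztig polynomials (Theorem \ref{Types}).

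Consider next a Shimura variety of Hodge type for a group $\mathbb G$, with hyperspecial level at $p>2$. Let $\mathcal S^b$ be its basic locus, let $X$ be the uniformizing variety and let $\mathcal L_{\xi}$ be an automorphic local system. Let $I$ be the inner form of $\mathbb G$ attached to the basic isogeny class, and let $\cA_{\xi}(I)$ be the multiset of its automorphic representations of type $\xi^{\vee}$ at infinity.

\begin{theoB}
For all $d$, there is an isomorphism
$$\rH^d(\mathcal S^b,\mathcal L_{\xi})\simeq\bigoplus_{\Pi\in\cA_{\xi}(I)}\ \bigoplus_{i+j=d}\Ext_J^j(\rH_i(X),\Pi_p)\otimes\Pi^p$$
compatible with $\mathbb G(\mathbb A_f^p)$ and with the Frobenius. The Frobenius acts semisimply. When $\xi$ is trivial, the terms of index $i$ form the part of weight $i$.
\end{theoB}

Now take $\mathrm{GU}(1,n-1)$ with $n\geq3$, at an odd prime $p$ which is inert or ramified. Let $\tmax$ be the dimension of the supersingular locus $\mathcal S^{\mathrm{ss}}$. At most two types $(B_{\delta},\rho_{\delta})$ are involved, with $\delta\in\{0,1\}$ in the inert case and $\delta\in\{0,2\}$ in the ramified case. Each has a Hecke algebra $\cH^{\delta}$ of type $\widetilde C_m$, where $m=\tmax-\delta$, and a representation $\Pi_p$ of $J$ gives an $\cH^{\delta}$-module $\Pi_p^{\delta}$. In Definition \ref{DefM} we introduce $\cH^{\delta}$-modules $M_0,\ldots,M_m$ by one generator and explicit relations.

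\begin{theoC}
\begin{enumerate}[label=\upshape (\arabic*), topsep=0pt]
\item For all $d$, we have $\rH_d(X)\simeq\bigoplus_{2i+\delta=d}\cind_{B_{\delta}}^J(\rho_{\delta})\otimes_{\cH^{\delta}}M_i$.
\item For all $d$, we have
$$\rH^d(\mathcal S^{\mathrm{ss}},\mathcal L_{\xi})\simeq\bigoplus_{\Pi\in\cA_{\xi}(I)}\ \bigoplus_{2i+\delta+j=d}\Ext^j_{\cH^{\delta}}(M_i,\Pi_p^{\delta})\otimes\Pi^p.$$
\item Assume that $p$ is inert or that $n$ is odd. Let $\pi$ be an irreducible $\cH^{\delta}$-module and put $k=m-i$. The groups $\Ext^j(M_i,\pi)$ vanish unless $\pi$ has the central character of an induced module $\chi\rtimes\mathbf 1_k$, with $\chi\in(\mathbb C^{\times})^i$ dominant. In that case
$$\Ext^j(M_i,\pi)\simeq\rH^j(\cH_k,\pi_{\chi})^{W_{\chi}},$$
where $\pi_{\chi}$ is the $\chi$-part of the Jacquet module, $\cH_k$ is the Hecke algebra of rank $k$ and $W_{\chi}$ is the stabilizer of $\chi$. If $\pi$ is tempered, this group is non-zero exactly when $j=k$, $\chi$ is unitary and $\pi$ is one specific summand $\mathrm{St}_k(\chi)$ of $\chi\rtimes\mathrm{St}_k$. It then has dimension $1$.
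\end{enumerate}
\end{theoC}

When $p$ is ramified and $n$ is even, (3) still holds for $\delta=2$. For $\delta=0$ we prove a variant of it if the hermitian space defining $J$ is not split. If it is split, we only obtain these Ext groups as the cohomology of an explicit finite complex. We do not evaluate the Ext groups of Theorem B for other Shimura varieties.

The proof of Theorem A does not use the irreducible components of $X_{\leq w}$. By the reduction method of \cite{He}, the homology has depth zero. It is therefore enough to study its invariants under the pro-unipotent radical $P^+$ of each parahoric subgroup $P$ of $J$. We replace $X_{\leq w}$ by a variety of Bott-Samelson type, and we cut it along the orbits of the parahoric subgroup of $G(\breve F)$ attached to $P$. Lang's theorem shows that each piece, modulo $P^+$, has the cohomology of a smooth projective Deligne-Lusztig variety for $P/P^+$. The combinatorics is that of Deodhar \cite{Deo}. The argument is modeled on the study of quotients of classical Deligne-Lusztig varieties in \cite{Lus98}, \cite{DMR} and \cite{Dud}. Parahoric orbits play a similar role for affine Springer fibers in \cite{GKM}, and related Mackey filtrations appear in \cite{Zhu25}.

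Theorem B follows because purity forces the Hochschild-Serre spectral sequence of \cite{Far} to degenerate. For Theorem C, purity says that the rows of the spectral sequence of the Bruhat-Tits stratification are projective resolutions. We identify the modules which they resolve, and we embed these in a localized quotient of the polynomial representation of the Hecke algebra. A variant of Kato's argument for the cyclicity of spherical vectors \cite{Kat} then shows that they are direct summands of parabolically induced modules.\\

\textbf{\textsc{Notations:}} The residue field of $F$ has $q_F$ elements and characteristic $p$, and $\mathbb F$ is an algebraic closure of it. We write $\breve F$ for the completed maximal unramified extension of $F$ and $\sigma$ for its Frobenius. Schemes over $\mathbb F$ are replaced by their perfections, and words such as smooth or projective refer to a model, see the appendix of \cite{Zhu17}. Cohomology has coefficients in $\Ql$ with $\ell\neq p$, and we fix an isomorphism $\Ql\simeq\mathbb C$. The length function of a Weyl group is denoted $l$.

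\section{The varieties $X_{\leq w}$ and their homology}
\label{Section1}

Fix a $\sigma$-stable Iwahori subgroup $\cI\subset G(\breve F)$. Let $\widetilde W=W_a\rtimes\Omega$ be the Iwahori-Weyl group, where $\Omega$ consists of the elements of length $0$. For a $\sigma$-stable parahoric subgroup $\cK\supset\cI$, the quotient $\Fl_{\cK}=G(\breve F)/\cK$ is a filtered union of projective varieties \cite{Zhu17}, \cite{BS}. The relative position of two points is denoted $\inv(y,y')\in W_{\cK}\backslash\widetilde W/W_{\cK}$. We put $\Fl:=\Fl_{\cI}$.

A basic $\sigma$-conjugacy class contains an element $b$ normalizing $\cI$. We fix such an element, with image $\tau\in\Omega$. Let $\Phi:=b\sigma$ act on $\Fl_{\cK}$, and let $\varphi:=\mathrm{Ad}(b)\circ\sigma$ act on $G(\breve F)$. Then $\Phi(gy)=\varphi(g)\Phi(y)$ and $J=G(\breve F)^{\varphi}$.

The Newton point of $b$ is central. Hence for $r$ divisible enough, $\sigma^r$ is trivial on $\widetilde W$ and $b\sigma(b)\cdots\sigma^{r-1}(b)\in z\cI$ for some central element $z\in G(F)$. By Lang's theorem
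$$\Fr:=z^{-1}\Phi^r$$
is conjugate to $\sigma^r$ under $\cI$. It is thus the Frobenius of an $\mathbb F_Q$-structure, with $Q=q_F^r$. It commutes with $J$ and $\Phi$, and it preserves relative positions and $\cI$-orbits. We say that an $\Fr$-module is \textbf{pure of weight $i$} if some power $\Fr^N$ acts on it as the scalar $Q^{Ni/2}$.

The variety $X_{\leq w}=\{y\in\Fl_{\cK}\,|\,\inv(y,\Phi(y))\leq w\}$ is locally of finite type \cite{HV}, and its irreducible components are projective. Normalize the intersection complex of the Schubert variety of $w$ so that it is $\Ql$, in degree $0$, on the open orbit. Being $\cK$-equivariant, it defines a complex on $\{(y,y')\,|\,\inv(y,y')\leq w\}$. We denote by $\cA_w$ its pullback under $y\mapsto(y,\Phi(y))$.

\begin{defi}
Let $X$ be a scheme locally of finite type over $\mathbb F$ with quasi-compact irreducible components, and let $\cA$ be a constructible complex on $X$. We define
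$$\rH_i(X,\cA):=\varinjlim_Z\rH^i_c(Z,\cA)^{\vee},$$
where $Z$ runs over the closed quasi-compact subsets of $X$. We omit $\cA$ when it is $\Ql$.
\end{defi}

For quasi-compact $X$, the group $\rH_i(X)$ is Borel-Moore homology. A closed subset and its complement give the usual long exact sequence.

\begin{lem}\label{Iwahori}
Let $w'\in\widetilde W$ be the longest element of the double coset $w$. Then $\rH_i(X_{\leq w},\cA_w)$ is a quotient of $\rH_i(X_{\leq w'},\cA_{w'})$, compatibly with $J$ and $\Fr$.
\end{lem}

\begin{proof}
The variety $X_{\leq w'}$ is the preimage of $X_{\leq w}$ under $\Fl\to\Fl_{\cK}$, and $\cA_{w'}$ is the pullback of $\cA_w$. The cohomology of the fiber $\cK/\cI$ is generated by Chern classes of line bundles on $\Fl$. By the Leray-Hirsch theorem, pullback is injective on cohomology.
\end{proof}

\textbf{Until the end of Section \ref{Section2} we work at Iwahori level}, unless otherwise stated.

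\begin{prop}\label{DepthZero}
The representation $\rH_i(X_{\leq w},\cA_w)$ has a finite filtration by subquotients of representations $\cind_P^J\rho$, where $P$ is a parahoric subgroup of $J$ and $\rho$ is a unipotent representation of $P/P^+$. It is finitely generated, and it is the sum of its subspaces of $P^+$-invariants as $P$ varies.
\end{prop}

\begin{proof}
The cohomology sheaves of $\cA_w$ are constant along the finitely many strata $X_x=\{y\,|\,\inv(y,\Phi(y))=x\}$. It is therefore enough to prove the first claim for $\rH_i(X_x)$. We use the reduction method of \cite{He} Section 4 and \cite{HN}, see also \cite{HZZ} for mixed characteristic. It gives the following alternative, up to $J$-equivariant universal homeomorphisms.
\begin{enumerate}[label={--},noitemsep,topsep=0pt]
\item If $x$ has minimal length in its $\sigma$-conjugacy class, then $X_x$ is empty or of the form $J\times^PY$, where $Y$ is a classical Deligne-Lusztig variety for $P/P^+$.
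\item Otherwise, $X_x$ is the union of a closed $\mathbb A^1$-bundle over some $X_{x'}$ and of an open $\mathbb G_m$-bundle over some $X_{x''}$, with $l(x'),l(x'')<l(x)$.
\end{enumerate}
The first claim follows by induction on $l(x)$. The category of smooth representations is locally noetherian, which gives finite generation. Finally, the subquotients of $\cind_P^J\rho$ have depth zero \cite{MP}, which gives the last claim.
\end{proof}

Let $\mathbf L$ be a connected reductive group over $\mathbb F$ with Frobenius $\varphi$ and flag variety $\mathcal B$. For a sequence $\mathbf s'=(s'_1,\ldots,s'_c)$ of simple reflections, put
$$Y(\mathbf s'):=\{(B_0,\ldots,B_c)\in\mathcal B^{c+1}\,|\,\inv(B_{j-1},B_j)\in\{1,s'_j\},\ B_c=\varphi(B_0)\}.$$

\begin{lem}\label{Finite}
The variety $Y=Y(\mathbf s')$ is smooth and projective of dimension $c$, and $\rH^i(Y)$ is pure of weight $i$.
\end{lem}

\begin{proof}
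The first claim is \cite{DL} 9.11. The eigenvalues of the Frobenius are roots of unity times half-integral powers of $q_F$ by \cite{Lus78} 3.9, and Deligne's theorem gives the exponent. By \cite{Lus98}, see also \cite{DMR} Proposition 3.4.2, a power of the Frobenius acts trivially on $\rH^{2c}(Y\times Y)(c)^{\mathbf L^{\varphi}}$. This space contains $\mathrm{End}_{\mathbf L^{\varphi}}(\rH^i(Y))$. That power is therefore central in this algebra, so it is a scalar on each isotypic component.
\end{proof}

\section{Galleries and purity of the Frobenius action}
\label{Section2}

Let $\cP\supset\cI$ be a $\varphi$-stable parahoric subgroup. Let $\cP^+$ be its pro-unipotent radical, $\mathbf L=\cP/\cP^+$ its reductive quotient and $\mathcal B=\cP/\cI$ the flag variety of $\mathbf L$. Put $P=\cP^{\varphi}$ and $P^+=(\cP^+)^{\varphi}$. Every parahoric subgroup of $J$ is conjugate to one of these finitely many groups $P$.

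The $\cP$-orbits in $\Fl$ are the $O_x=\cP x\cI/\cI$, where $x$ runs over the set ${}^{\cP}\widetilde W$ of minimal representatives of $W_{\cP}\backslash\widetilde W$. We have $\Phi(O_x)=O_{\Phi(x)}$ with $\Phi(x):=\tau\sigma(x)$, and $l(\Phi(x))=l(x)$. Since $x$ is minimal, we have $(\cP\cap x\cI x^{-1})\cP^+=\cI$. We obtain a $\cP$-equivariant map
$$\beta:O_x\to\mathcal B,\qquad gx\cI\mapsto g\cI,$$
such that $\beta\circ\Phi=\varphi\circ\beta$. Its fibers are the $\cP^+$-orbits, and they are affine spaces of dimension $l(x)$. The stabilizer $\cP^+\cap x\cI x^{-1}$ is connected, since it is a product of affine root subgroups and of the pro-unipotent part of a torus.

For a simple reflection $s$, the \textbf{$s$-line} through $y\in\Fl$ is $\{y'\,|\,\inv(y,y')\in\{1,s\}\}\simeq\mathbb P^1$.

\begin{lem}\label{Lines}
Let $y\in O_x$ and let $D$ be the $s$-line through $y$. Exactly one of the following holds.
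\begin{enumerate}[label=\upshape (\roman*), topsep=0pt, noitemsep]
\item $xs=s'x$ for a simple reflection $s'$ of $W_{\cP}$. Then $D\subset O_x$, and $\beta$ maps $D$ isomorphically onto the $s'$-line through $\beta(y)$.
\item $xs\in{}^{\cP}\widetilde W$. Then $D$ meets the smaller of the orbits $O_x,O_{xs}$ in a point and the larger in an affine line, and $\beta$ is constant on $D$.
\end{enumerate}
\end{lem}

\begin{proof}
The alternative on $xs$ is Deodhar's lemma. By equivariance we may take $y=x\cI$. In case (ii) we may also assume $xs>x$, as $D$ is the $s$-line through $xs\cI$ too. Then $D$ is the union of $x\cI$ and of $U_{x\alpha}xs\cI$, where $\alpha$ is the simple affine root of $s$. In case (i), $x\alpha$ is the simple root of $s'$. In case (ii), we have $U_{x\alpha}\subset\cI$. Both descriptions follow.
\end{proof}

Let $\mathbf w=(s_1,\ldots,s_a;\omega)$ consist of simple reflections and of an element $\omega\in\Omega$. The group $\Omega$ acts on $\Fl$ on the right. We put $\Phi'(y):=\Phi(y)\omega^{-1}$ and
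$$X(\mathbf w):=\{(y_0,\ldots,y_a)\in\Fl^{a+1}\,|\,\inv(y_{j-1},y_j)\in\{1,s_j\},\ y_a=\Phi'(y_0)\}.$$
Unlike $Y(\mathbf s')$, this variety is singular in general.

\begin{defi}
A \textbf{gallery} is a sequence $\gamma=(x_0,\ldots,x_a)$ in ${}^{\cP}\widetilde W$ such that $x_a\omega=\Phi(x_0)$ and such that each step $j$ is of one of the following types:
\begin{enumerate}[label=\upshape (\roman*), topsep=0pt, noitemsep]
\item $x_{j-1}s_j=s'_jx_{j-1}$ for a simple reflection $s'_j$ of $W_{\cP}$, and $x_j=x_{j-1}$,
\item $x_{j-1}s_j\in{}^{\cP}\widetilde W$ and $x_j\in\{x_{j-1},x_{j-1}s_j\}$.
\end{enumerate}
Let $e(\gamma)$ be the number of steps of type (ii) with $x_js_j<x_j$. Let $Y_{\gamma}:=Y(\mathbf s')$, where $\mathbf s'$ lists the reflections $s'_j$ of the steps of type (i).
\end{defi}

By Lemma \ref{Lines}, $X(\mathbf w)$ is the disjoint union of the $P$-stable locally closed subvarieties
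$$X_{\gamma}:=X(\mathbf w)\cap(O_{x_0}\times\cdots\times O_{x_a}),$$
and $\beta$ induces a map $\beta:X_{\gamma}\to Y_{\gamma}$.

\begin{prop}\label{Stratum}
The variety $X_{\gamma}$ is rationally smooth of pure dimension $\dim Y_{\gamma}+e(\gamma)$, and $\beta^*$ is an isomorphism $\rH^{\bullet}(Y_{\gamma})\simeq\rH^{\bullet}(X_{\gamma})^{P^+}$.
\end{prop}

\begin{proof}
Let $Z$ be the variety of all $(y_j)\in\prod_jO_{x_j}$ with $\inv(y_{j-1},y_j)\in\{1,s_j\}$. Let $\overline Z$ be defined like $Y_{\gamma}$, but without the condition involving $\varphi$. We choose the $y_j$ one after the other above a point of $\overline Z$. The point $y_0$ moves in an affine space of dimension $l(x_0)$. By Lemma \ref{Lines}, each later point is uniquely determined, except at $e(\gamma)$ steps where it moves in an affine line. Hence $Z\to\overline Z$ is a tower of fibrations in affine spaces, of relative dimension $l(x_0)+e(\gamma)$. Let $Z'\subset Z$ be the preimage of $Y_{\gamma}$. It is defined by $\beta(y_a)=\beta(\Phi'(y_0))$.

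Let $N$ be the quotient of $\cP^+$ by a $\varphi$-stable congruence subgroup which is normal in $\cP$ and acts trivially on all the $O_{x_j}$. It is a connected unipotent group, and $P^+\to N^{\varphi}$ is surjective. Consider
$$\widetilde Z:=\{(y,h)\in Z\times N\,|\,y_a=h\Phi'(y_0)\}.$$
The fibers of $\beta$ on $O_{x_a}$ are $N$-orbits. The projection $\widetilde Z\to Z'$ is thus a base change of the action map $N\times O_{x_a}\to O_{x_a}\times_{\mathcal B}O_{x_a}$. This map is smooth, and its fibers are torsors under connected unipotent groups of dimension $\dim N-l(x_a)$. Since $l(x_a)=l(x_0)$, we find that $\widetilde Z$ is smooth of dimension $\dim Y_{\gamma}+e(\gamma)+\dim N$, and that $\widetilde Z\to Y_{\gamma}$ induces an isomorphism on cohomology.

On the other hand, the map
$$N\times X_{\gamma}\to\widetilde Z,\qquad(g,y)\mapsto(gy,\,g\varphi(g)^{-1})$$
is a base change of the Lang map of $N$. It is a torsor under $N^{\varphi}$, acting by $g_0\cdot(g,y)=(gg_0^{-1},g_0y)$. This proves the first claim, and it gives
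$$\rH^{\bullet}(\widetilde Z)\simeq\rH^{\bullet}(N\times X_{\gamma})^{N^{\varphi}}\simeq\rH^{\bullet}(X_{\gamma})^{P^+}.$$
The composite $N\times X_{\gamma}\to Y_{\gamma}$ is $(g,y)\mapsto\beta(y)$, so the resulting isomorphism is $\beta^*$.
\end{proof}

\begin{theo}\label{Decomposition}
There is an isomorphism, compatible with $P/P^+$ and with $\Fr$,
$$\rH_i(X(\mathbf w))^{P^+}\simeq\bigoplus_{\gamma}\rH_{i-2e(\gamma)}(Y_{\gamma})(e(\gamma)).$$
\end{theo}

\begin{proof}
Let $\overline X_{\gamma}$ be the closure of $X_{\gamma}$, and let $\widehat X_{\gamma}\subset\overline X_{\gamma}\times Y_{\gamma}$ be the closure of the graph of $\beta$. Both are projective, and $\widehat X_{\gamma}\to\overline X_{\gamma}$ is an isomorphism over $X_{\gamma}$. We compose Poincar\'e duality on $Y_{\gamma}$, pullback to $\widehat X_{\gamma}$, cap product with the fundamental class of a $P$-equivariant model over $\mathbb F_Q$, and pushforward. This gives an equivariant map
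$$\iota_{\gamma}:\rH_{i-2e(\gamma)}(Y_{\gamma})(e(\gamma))\to\rH_i(\overline X_{\gamma})^{P^+}.$$
By Proposition \ref{Stratum} and Poincar\'e duality on $X_{\gamma}$, its composite with the restriction to $\rH_i(X_{\gamma})^{P^+}$ is an isomorphism.

The variety $X(\mathbf w)$ is exhausted by closed finite unions $V$ of strata. If $X_{\gamma}\subset V$ has $\sum_jl(x_j)$ maximal, then it is open in $V$. The map $\iota_{\gamma}$ splits the long exact sequence, so that
$$\rH_i(V)^{P^+}=\rH_i(V\setminus X_{\gamma})^{P^+}\oplus\mathrm{Im}(\iota_{\gamma}).$$
We conclude by induction and by passing to the limit.
\end{proof}

\begin{proof}[Proof of Theorem A]
By Lemma \ref{Iwahori} we may work at Iwahori level. Let $\mathbf w$ be a reduced expression of $w$. The map $f:X(\mathbf w)\to X_{\leq w}$, $(y_j)\mapsto y_0$, is a base change of the Bott-Samelson resolution of $\{(y,y')\,|\,\inv(y,y')\leq w\}$. We apply the $\cI$-equivariant decomposition theorem to the resolution of the Schubert variety. By proper base change, $\cA_w$ is a direct summand of $\mathrm Rf_*\Ql$. Moreover, it comes from an isotypic component of a perverse cohomology sheaf, and such a component is stable under $\Fr$. Hence $\rH_i(X_{\leq w},\cA_w)$ is a subquotient of $\rH_i(X(\mathbf w))$, compatibly with $J$ and $\Fr$.

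Only finitely many varieties occur among the $Y_{\gamma}$, since they are attached to words of length at most $a$. By Theorem \ref{Decomposition} and Lemma \ref{Finite}, a single power $\Fr^N$ acts as $Q^{-Ni/2}$ on $\rH_i(X_{\leq w},\cA_w)^{P^+}$ for all parahoric subgroups $P$ of $J$. Proposition \ref{DepthZero} completes the proof.
\end{proof}

The same argument computes these invariants. Let $\mathbb H$ be the Hecke algebra of $\widetilde W$ over $\mathbb Z[t^{\pm1}]$, with $(T_s-t^2)(T_s+1)=0$. Let $C_w=\sum_{y\leq w}P_{y,w}(t^2)T_y$ be its Kazhdan-Lusztig basis. The $T_x$ with $x\in{}^{\cP}\widetilde W$ form a basis of $\mathbb H$ as a left module over the Hecke algebra $\mathbb H_{\cP}$ of $W_{\cP}$. For $h\in\mathbb H$, let $h_x\in\mathbb H_{\cP}$ be the coefficient of $T_{\Phi(x)}$ in $T_xh$. Let $\mathcal R$ be the $\mathbb Z[t^{\pm1}]$-linear map on $\mathbb H_{\cP}$ given by
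$$\mathcal R(C_y)=\sum_i[\mathrm{IH}^i(\overline{X^{\mathbf L}(y)})^{\vee}]\,t^i,$$
where $X^{\mathbf L}(y)$ is the classical Deligne-Lusztig variety. These graded representations of $P/P^+$ are determined in \cite{Lus84}.

\begin{theo}\label{Types}
We have
$$\sum_i[\rH_i(X_{\leq w},\cA_w)^{P^+}]\,t^i=\sum_{x\in{}^{\cP}\widetilde W}\mathcal R((C_w)_x).$$
Each term on the right is the class of a graded representation, and the total multiplicities may be infinite.
\end{theo}

\begin{proof}
Define a linear map $V_x$ on $\mathbb H$ by $V_x(C_w)=\sum_i[\rH_i(X_{\leq w}\cap O_x,\cA_w)^{P^+}]\,t^i$. Filter $X(\mathbf w)$ according to the orbit of $y_0$. By the proof of Theorem \ref{Decomposition}, the boundary maps vanish on $P^+$-invariants. The same then holds for the direct summand $\cA_w$, so the left-hand side is $\sum_xV_x(C_w)$.

It remains to see that $V_x(h)=\mathcal R(h_x)$. We may take $h=(1+T_{s_1})\cdots(1+T_{s_a})T_{\omega}$, since such elements span $\mathbb H$. The decomposition theorem, for $G$ and for $\mathbf L$, and the proof of Theorem \ref{Decomposition} give
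$$V_x(h)=\sum_{\gamma,\ x_0=x}t^{2e(\gamma)}\,\mathcal R\Big(\prod_{j\text{ of type (i)}}(1+T_{s'_j})\Big).$$
Now $T_x(1+T_s)$ equals $(1+T_{s'})T_x$ in case (i) of Lemma \ref{Lines}. In case (ii) it equals $T_x+T_{xs}$ if $xs>x$, and $t^2(T_x+T_{xs})$ if $xs<x$. Thus $\mathcal R(h_x)$ is given by the same sum, with $e(\gamma)$ replaced by the number of steps of type (ii) such that $x_{j-1}s_j<x_{j-1}$. The two numbers differ by $l(x_a)-l(x_0)=0$.
\end{proof}

\begin{corol}
At any parahoric level, $\rH_i(X_{\leq w},\cA_w)$ has no non-zero Iwahori-fixed vector when $i$ is odd. If $G$ is a restriction of scalars of $\mathrm{GL}_n$, it vanishes for odd $i$.
\end{corol}

\begin{proof}
When $\cP=\cI$ every $Y_{\gamma}$ is a point, which gives the first claim. Finite general linear groups only have unipotent representations in the principal series. In that case Proposition \ref{DepthZero} and \cite{Bor} show that the homology is generated by its Iwahori-fixed vectors.
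\end{proof}

\begin{corol}
Let $\mathcal M$ be a basic Rapoport-Zink space of unramified EL or PEL type with hyperspecial level, and let $D$ be the dimension of its generic fiber $\mathcal M^{\mathrm{an}}$. Then $\rH^d_c(\mathcal M^{\mathrm{an}}\widehat\otimes\,\mathbb C_p)\simeq\rH_{2D-d}(\mathcal M_{\mathrm{red}})(-D)$ is pure of weight $d$.
\end{corol}

\begin{proof}
The tubes of the projective subvarieties $Z\subset\mathcal M_{\mathrm{red}}$ form an exhaustive family of open subsets of $\mathcal M^{\mathrm{an}}$. As $\mathcal M$ is formally smooth, Berkovich's comparison theorem \cite{Ber} and Poincar\'e duality identify $\rH^d_c$ of the tube with $\rH^{2D-d}(Z)^{\vee}(-D)$, as in \cite{M2}. By \cite{Zhu17}, the perfection of $\mathcal M_{\mathrm{red}}$ is a variety $X_{\leq w}$ with $w$ minuscule, and Theorem A applies.
\end{proof}

\section{The cohomology of the basic locus}
\label{Section3}

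We use the notations of Theorem B. The group $I$ is compact modulo center at infinity, and it satisfies $I(\mathbb Q_p)=J$ and $I(\mathbb A_f^p)=\mathbb G(\mathbb A_f^p)$. For $K^p\subset\mathbb G(\mathbb A_f^p)$ small enough, the uniformization theorem (\cite{RZ} Theorem 6.30 for PEL type, \cite{XZ} Section 7.2 for Hodge type) gives
\begin{equation}\label{unif}
\mathcal S^b_{K^p}\simeq I(\mathbb Q)\backslash\big(X\times\mathbb G(\mathbb A_f^p)/K^p\big).\tag{$U$}
\end{equation}
Here $X=X_{\leq w}$ with $w$ minuscule, and the Frobenius of $\mathcal S^b_{K^p}$ is induced by a power of $\Phi$. Let $\xi$ be an irreducible algebraic representation of $\mathbb G$. The local system $\mathcal L_{\xi}$ is the quotient of the constant sheaf with fiber $\xi$ by $I(\mathbb Q)$. We write $\rH^d(\mathcal S^b,\mathcal L_{\xi})$ for the limit of the cohomology over all $K^p$.

\begin{proof}[Proof of Theorem B]
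The right-hand side of \eqref{unif} is a finite disjoint union of projective varieties $\Gamma\backslash X$, with $\Gamma\subset J$ discrete, cocompact and torsion free. The stabilizer in $\Gamma$ of a non-empty quasi-compact subset of $X$ is finite, hence trivial. The covering $X\to\Gamma\backslash X$ is therefore split over the strata of a finite stratification. By d\'evissage along these strata, the homology complex of $\Gamma\backslash X$ is obtained from that of $X$ by taking derived coinvariants. Dualizing, we get a spectral sequence
$$\Ext^j_{\Gamma}(\rH_i(X),\xi)=\Ext^j_J(\rH_i(X),\mathrm{Ind}_{\Gamma}^J\xi)\implies\rH^{i+j}(\Gamma\backslash X,\mathcal L_{\xi}).$$
The sum of the $\mathrm{Ind}_{\Gamma}^J\xi$ is the space of smooth $I(\mathbb Q)$-equivariant functions $I(\mathbb A_f)/K^p\to\xi$, which is $\bigoplus_{\Pi}\Pi_p\otimes(\Pi^p)^{K^p}$. Since $\rH_i(X)$ is finitely generated, we obtain in the limit
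$$E_2^{j,i}=\bigoplus_{\Pi\in\cA_{\xi}(I)}\Ext^j_J(\rH_i(X),\Pi_p)\otimes\Pi^p\implies\rH^{i+j}(\mathcal S^b,\mathcal L_{\xi}).$$
This is the special fiber version of the spectral sequence of \cite{Far}.

As $\Fr$ commutes with $J$, it acts on the spectral sequence and commutes with $\mathbb G(\mathbb A_f^p)$. By Theorem A, a power $\Fr^N$ acts on the $i$-th row as $Q^{Ni/2}$. All the differentials therefore vanish, and the eigenspaces of $\Fr^N$ split the filtration on the abutment. Finally $\Phi^r=z\Fr$, and $z$ acts on the terms attached to $\Pi$ through the central character of $\Pi_p$. A power of the Frobenius is thus a scalar on each summand. If $\xi$ is trivial then $z$ has finite order on each $\Gamma\backslash X$, which gives the claim on weights.
\end{proof}

This proof only uses \eqref{unif} together with the finite generation and the purity of $\rH_i(X)$. We will apply it again at a ramified prime.

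\section{The modules $M_i$ over the affine Hecke algebra of type $\widetilde C_m$}
\label{Section4}

Fix real numbers $q,q_0>1$ and $q_{\infty}\geq1$. For $m\geq1$, let $\cH=\cH_m$ be the $\mathbb C$-algebra generated by $T_0,\ldots,T_m$, subject to the braid relations of type $\widetilde C_m$ and to $(T_r-q_r)(T_r+1)=0$. Here $q_r=q$ for $0<r<m$ and $q_m=q_{\infty}$. It has the characters $\mathbf 1_m:T_r\mapsto q_r$ and $\mathrm{St}_m:T_r\mapsto-1$. We put $\cH_0=\mathbb C$, and
$$u:=\sqrt{q_0q_{\infty}},\qquad v:=\sqrt{q_0/q_{\infty}}.$$
For $1\leq r<m$, define
$$U_1:=T_0,\quad U_{r+1}:=T_rU_rT_r^{-1},\qquad x_m:=u^{-1}T_mU_m,\quad x_r:=q^{-1}T_rx_{r+1}T_r.$$
We recall some facts from \cite{Lus89} and \cite{Sah}. The $x_r$ generate a Laurent polynomial ring $A$. The Weyl group $W_m=\langle s_1,\ldots,s_m\rangle$ acts on it, with $s_r$ exchanging $x_r$ and $x_{r+1}$ for $r<m$, and $s_m$ inverting $x_m$. The center of $\cH$ is $A^{W_m}$. The algebra $\cH$ is the tensor product, in either order, of $A$ and $\langle T_1,\ldots,T_m\rangle$. By the symmetry of the Dynkin diagram, the same holds with $\cH_f:=\langle T_0,\ldots,T_{m-1}\rangle$ in place of the latter algebra.

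Put $D_r:=T_r-q$ for $1\leq r<m$ and $D_m:=U_m-q_0$. Note that $T_m=v^{-1}x_m(1+D_m)$. On the polynomial representation $\cH\otimes_{\cH_f}\mathbf 1=A$, the element $D_r$ acts as $c_r\cdot(s_r-1)$, where
$$c_r=\frac{x_r-qx_{r+1}}{x_r-x_{r+1}}\quad(r<m),\qquad c_m=\frac{(x_m-u)(x_m+v)}{x_m^2-1}.$$
A finite-dimensional module is \textbf{tempered} if all its weights satisfy $|x_1\cdots x_r|\leq1$ for all $r$.

Write $m=i+k$. If $k\geq1$, the elements $U_{i+1},T_{i+1},\ldots,T_m$ generate a copy of $\cH_k$. It commutes with $A_i:=\mathbb C[x_1^{\pm1},\ldots,x_i^{\pm1}]$, and its character $\mathbf 1_k$ has weight
$$(x_{i+1},\ldots,x_m)=\lambda_k:=(uq^{k-1},\ldots,uq,u).$$
For $\chi\in(\mathbb C^{\times})^i$ and an $\cH_k$-module $\pi'$, we put $\chi\rtimes\pi':=\cH\otimes_{A_i\otimes\cH_k}(\chi\boxtimes\pi')$. We call $\chi$ \textbf{dominant} if $|\chi_1|\geq\ldots\geq|\chi_i|\geq1$. We write $W_{\chi}$ for its stabilizer in $W_i$, and $\pi_{\chi}$ for the generalized $\chi$-eigenspace of $A_i$ in an $\cH$-module $\pi$.

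\begin{defi}\label{DefM}
Let $M_i$ be the $\cH$-module generated by a vector $\eta$ subject to the relations
$$T_r\eta=q_r\eta\ \text{ for all }r\neq i,\qquad U_{i+1}\eta=q_0\eta\ \text{ if }i<m.$$
For $m=0$ we put $M_0=\mathbb C$. Let also $N_i:=\cH\otimes_{\cH_k}\mathbf 1_k$, and
$$\rH^j(\cH_k,\pi):=\Ext^j_{\cH_k}(\mathbf 1_k,\pi)=\Ext^j_{\cH}(N_i,\pi).$$
\end{defi}

Thus $M_0=\mathbf 1_m$, the module $M_m$ is the polynomial representation, and $M_i$ is a quotient of $N_i$. The center of $\cH$ acts on $N_i$ through its quotient $Z:=A_i^{W_i}$. Let $K$ be the fraction field of $Z$.

We now build a model for these modules. For $S=\{a_1<\ldots<a_k\}\subset\{1,\ldots,m\}$, let $Y_S\subset(\mathbb C^{\times})^m$ be defined by $(x_{a_1},\ldots,x_{a_k})=\lambda_k$. Each $c_r$ is regular at the generic point of $Y_S$. It vanishes on $Y_S$ exactly when $s_r(Y_S)$ is not one of the $Y_{S'}$, that is when $r,r+1\in S$ or $r=m\in S$. Hence $\cH$ preserves the ideal of $\bigcup_SY_S$ in $A$. Tensoring the quotient with $K$, we see that $\cH$ acts by the same formulas on
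$$\cY:=\bigoplus_S\mathbb C(Y_S).$$
Let $Y_0$ be the component with $S=\{i+1,\ldots,m\}$, and let $\cY_0=\mathbb C(x_1,\ldots,x_i)$ be the corresponding summand. The algebra $\cH_k$ acts on $\cY_0$ through $\mathbf 1_k$. Define
$$g:=\prod_{r=1}^i\frac{x_r-uq^{k-1}}{x_r-uq^{-1}}\in\cY_0,\qquad c(x):=\frac{x+v}{x^2-1}\prod_{\substack{-1\leq j\leq k\\ j\neq k-1}}(x-uq^j).$$
For $1\leq r<m$, the element $\tau_r:=(x_r-x_{r+1})D_r+(x_r-qx_{r+1})$ acts as $(x_r-qx_{r+1})s_r$. If $i\geq1$, we put
$$\partial_r:=D_r\quad(1\leq r<i),\qquad\partial_i:=q^{-k}\,\tau_i\cdots\tau_{m-1}\,D_m\,T_{m-1}\cdots T_i,$$
and we write $s\in W_i$ for the reflection which inverts $x_i$.

\begin{lem}\label{Model}
\begin{enumerate}[label=\upshape (\arabic*), topsep=0pt]
\item For $f\in\cY_0$, we have $\partial_r(fg)=c_r\cdot(s_rf-f)g$ if $r<i$, and $\partial_i(fg)=c(x_i)(sf-f)g$.
\item The map $N_i\to\Hom_K(\cY_0,\cY)$, $h\otimes1\mapsto h|_{\cY_0}$, is injective.
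\item There is an isomorphism $M_i\simeq\cH g$ sending $\eta$ to $g$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) The first formula holds because $g$ is symmetric. For $i\leq r\leq m$, let $Y^{(r)}$ be the component whose free coordinates are $x_1,\ldots,x_{i-1}$ and $x:=x_r$. On $Y^{(r+1)}$ we have
$$c_r=q\,\frac{x-uq^{m-2-r}}{x-uq^{m-1-r}}.$$
The function $T_{m-1}\cdots T_i(fg)$ is supported on $Y^{(i)},\ldots,Y^{(m)}$. Its component on $Y^{(m)}$ is $fg$ multiplied by the product of these $c_r$, which is $q^k(x-uq^{-1})/(x-uq^{k-1})$. This component is therefore $q^kg'f$, where $g'$ is the product of the first $i-1$ factors of $g$. The operator $D_m$ kills the other components. Hence
\begin{equation}\label{star}
D_mT_{m-1}\cdots T_i(fg)=q^kg'c_m(x)(sf-f),\quad\text{supported on }Y^{(m)}.\tag{$*$}
\end{equation}
The operator $\tau_i\cdots\tau_{m-1}$ moves this function back to $Y_0$ and multiplies it by $\prod_{j=1}^k(x-uq^j)$. This gives the second formula.

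(2) The module $N_i$ is free over $A_i$ on the $T_w\otimes1$, where $w$ runs over the minimal representatives of $W_m/\langle s_{i+1},\ldots,s_m\rangle$. Each such $w$ sends $Y_0$ to some $Y_S$. By induction on the length,
$$T_w|_{\cY_0}=\sum_{w'\leq w}a_{w,w'}\,w',$$
where $w'$ runs over minimal representatives, $a_{w,w'}\in\mathbb C(w'Y_0)$ and $a_{w,w}\neq0$. We conclude by the linear independence of distinct field embeddings.

(3) The function $g$ satisfies the relations of $\eta$ which lie in $\cH_k$, and those with $0<r<i$. Let $i\geq1$. By \eqref{star} with $f=1$, we have $D_mT_{m-1}\cdots T_1g=0$, which means $T_0g=q_0g$. We obtain a surjection $M_i\to\cH g$.

The space $\langle T_1,\ldots,T_{m-1}\rangle\eta$ is generated over $\langle T_2,\ldots,T_{m-1}\rangle$ by $\eta$ and, if $i<m$, by $T_1^{-1}\cdots T_i^{-1}\eta$. By the defining relations, $T_0$ acts as $q_0$ on these vectors, hence on the whole space. This space is therefore $\cH_f\eta$. Using $\cH=A\cH_f$ and the Bernstein relations for $T_1,\ldots,T_{m-1}$, we get $M_i=\sum_wT_wA_i\eta$, where $w$ runs over the minimal representatives of $\mathfrak S_m/(\mathfrak S_i\times\mathfrak S_k)$. These $w$ send $Y_0$ to distinct components. The triangularity in (2) then shows that $\sum_wT_wf_wg=0$ forces all the $f_w$ to vanish.
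\end{proof}

We identify $\cY_0$ with $\mathbb C(x_1,\ldots,x_i)$ through $f\mapsto fg$. Let $R\subset\mathrm{End}_K(\cY_0)$ be the algebra generated by $A_i$ and $\partial_1,\ldots,\partial_i$. By Lemma \ref{Model} (1), we have
$$R\subset\mathrm{End}_Z(A_i),\qquad R=A_i\oplus\sum_rR\partial_r.$$
By Lemma \ref{Model} (2), composition makes $N_i$ into a right $R$-module. Hence $R$ acts on $\rH^j(\cH_k,\pi)$, and this action extends the natural action of $A_i$.

\begin{theo}\label{Summand}
Assume that $u\geq q$, and let $\pi$ be an $\cH$-module.
\begin{enumerate}[label=\upshape (\arabic*), topsep=0pt]
\item The module $M_i$ is a direct summand of $N_i$, and $\Ext^j_{\cH}(M_i,\pi)$ is the common kernel of $\partial_1,\ldots,\partial_i$ on $\rH^j(\cH_k,\pi)$.
\item Assume also that $v\geq1$ and that $\pi$ is irreducible. Then $\Ext^j_{\cH}(M_i,\pi)=0$ unless the central character of $\pi$ is the orbit of $(\chi,\lambda_k)$ for some dominant $\chi$. In that case $W_{\chi}$ acts on $\rH^j(\cH_k,\pi_{\chi})$, and
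$$\Ext^j_{\cH}(M_i,\pi)\simeq\rH^j(\cH_k,\pi_{\chi})^{W_{\chi}}.$$
\end{enumerate}
\end{theo}

\begin{proof}
We look for $e\in R$ such that $e(A_i)\subset Z$ and $e(1)=1$. Such an element is a projector of $\cY_0$ onto the line $Kg$. By Lemma \ref{Model}, evaluation at $g$ is then an isomorphism $N_ie\simeq M_i$. Moreover $\partial_re=0$ and $e-1\in\sum_rR\partial_r$, so on any $R$-module the image of $e$ is the common kernel of the $\partial_r$. This will prove (1).

The values $e(1)$, for $e\in R$ with $e(A_i)\subset Z$, form an ideal of $Z$ whose formation commutes with completion. We may thus complete at a maximal ideal of $Z$, that is at an orbit $W_i\chi$. For $\chi'$ in this orbit, let $1_{\chi'}\in\widehat A_i$ be the corresponding idempotent.

\textbf{Case} $v\geq1$. Choose $\chi$ dominant. We claim that $w\circ1_{\chi}\in\widehat R$ for all $w\in W_i$. Let $s'$ be a simple reflection of $W_i$ with $s'w>w$. Let $\alpha$ be its root, equal to $x_r/x_{r+1}$ or to $x_i$, and let $\partial=c'\cdot(s'-1)$ be the corresponding generator of $R$. Dominance gives $|\alpha(s'w\chi)|\leq1$. Now $1/c'$ is regular wherever $|\alpha|\leq1$. This is clear for $c_r$. For $c$, the zeros $-v$ and $uq^j$ of the numerator are simple and of modulus at least $1$, and those of modulus $1$ cancel against the denominator. Therefore
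$$s'\circ1_{w\chi}=1_{s'w\chi}\circ(1+c'^{-1}\partial)\circ1_{w\chi}\in\widehat R,$$
and the claim follows by induction. We may then take $e=|W_{\chi}|^{-1}\sum_{w\in W_i}w\circ1_{\chi}$.

\textbf{Case} $v<1$. Choose $\chi=(\chi',\chi'')$, where $\chi''$ consists of all the negative real coordinates and $\chi'$ is dominant. Let $W''\subset W_i$ be the Weyl group of the coordinates of $\chi''$, and let $1''$ be the sum of the idempotents of the orbit $W''\chi$. The previous argument shows that $w\circ1''\in\widehat R$ for every $w$ which is minimal in $wW''$. Indeed, each root met along the way involves a coordinate of $\chi'$. If it involves no coordinate of $\chi''$, we argue as before, and the zero $-v$ is not met. If it does, its value is not a positive real number.

On $1''\widehat A_i$ the functions $c(x_i)$ and $c_m(x_i)$ differ by a unit, provided that $\chi''$ is non-empty. Hence $1''\widehat R1''$ contains the operators by which the finite Hecke algebra of $W''$, with parameters $q$ and $q_0$, acts in the polynomial representation. The idempotent of its trivial character gives a projector $e''$ of $1''\widehat A_i$ onto the $W''$-invariants. The operator $\sum_ww\circ e''$, summed over the minimal representatives, has image in $\widehat Z$ and sends $1$ to a positive integer. This proves (1).

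For (2), the condition on the central character says that it factors through $Z$, and this is clearly necessary. The finite-dimensional space $\rH^j(\cH_k,\pi)$ is then an $\widehat R$-module, and $1_{\chi}$ cuts out $\rH^j(\cH_k,\pi_{\chi})$. The elements $w\circ1_{\chi}$ with $w\in W_{\chi}$ define the action of $W_{\chi}$, and $e_{\chi}:=1_{\chi}e$ is the projector onto the invariants. Since $ee_{\chi}=e$ and $e_{\chi}e=e_{\chi}$, the images of $e$ and $e_{\chi}$ are isomorphic.
\end{proof}

For unitary $\chi$, the module $\chi\rtimes\mathrm{St}_k$ is tempered and semisimple \cite{Opd}.

\begin{corol}\label{Tempered}
Assume that $u\geq q$ and $v\geq1$. For each unitary $\chi\in(\mathbb C^{\times})^i$, there is a unique irreducible summand $\mathrm{St}_k(\chi)$ of $\chi\rtimes\mathrm{St}_k$ such that $\Ext^k_{\cH}(M_i,\mathrm{St}_k(\chi))\neq0$. This group has dimension $1$. All the other groups $\Ext^j_{\cH}(M_i,\pi)$ with $\pi$ irreducible and tempered vanish.
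\end{corol}

\begin{proof}
We first check that $\mathrm{St}_k$ is the only irreducible tempered $\cH_k$-module with the central character of $\mathbf 1_k$. The weight $\lambda_k$ is regular, and the positive roots along which the intertwining operators fail to be invertible at $\lambda_k$ are exactly the simple roots. As in \cite{Rod}, every irreducible module with this central character therefore has a weight $w_S\lambda_k$, where $w_S$ is the longest element of a standard parabolic subgroup $\langle S\rangle$ of $W_k$, and this weight determines the module. If $s_r\notin S$, the product of the first $r$ coordinates is the same for $w_S\lambda_k$ as for $\lambda_k$, so it exceeds $1$. Temperedness thus forces $w_S\lambda_k=\lambda_k^{-1}$, which is the weight of $\mathrm{St}_k$. The resolution of $\mathbf 1_k$ by modules induced from the finite parabolic subalgebras \cite{OS} shows that $\rH^j(\cH_k,\mathrm{St}_k)$ is $\mathbb C$ for $j=k$ and zero otherwise.

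Let $\pi$ be irreducible and tempered with $\Ext^j(M_i,\pi)\neq0$, and let $\chi$ be as in Theorem \ref{Summand}. As $\pi_{\chi}\neq0$ and $\chi$ is dominant, $\chi$ is unitary. Then $\pi_{\chi}$ is a tempered $\cH_k$-module, so only its composition factors $\mathrm{St}_k$ contribute. It follows that $j=k$ and that $\pi$ contains $\chi\boxtimes\mathrm{St}_k$. Hence $\pi$ is a summand of $\chi\rtimes\mathrm{St}_k$.

It remains to show that $\Ext^k(M_i,\chi\rtimes\mathrm{St}_k)$ has dimension $1$ for all unitary $\chi$. By the above, this dimension is an Euler characteristic up to sign. Being a summand of $N_i$, the module $M_i$ has a finite resolution by finitely generated projective modules, so the Euler characteristic does not depend on $\chi$. For generic $\chi$, the group $W_{\chi}$ is trivial and the weight $(\chi,\lambda_k^{-1})$ has multiplicity one. The dimension is therefore $1$.
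\end{proof}

\section{The homology of the Rapoport-Zink space of signature $(1,n-1)$}
\label{Section5}

Let $p$ be odd, let $E/\mathbb Q_p$ be a quadratic extension and let $n\geq3$. Let $X$ be the reduced special fiber of a basic Rapoport-Zink space of principally polarized unitary $p$-divisible groups of signature $(1,n-1)$. We recall its structure from \cite{VW} if $E$ is unramified (the inert case), and from \cite{RTW} if $E$ is ramified.

We have $J=\mathrm{GU}(C)$ for an $n$-dimensional hermitian space $C$, whose Witt index is $\tmax$. We have $X=J\times^{J^{\circ}}X^{\circ}$, where $X^{\circ}$ is the part of height $0$ and $J^{\circ}$ is the group of similitudes with unit multiplier. The Bruhat-Tits strata of $X^{\circ}$ are indexed by the vertex lattices of $C$, and the closure relations are given by inclusion. A stratum of dimension $\theta$ is a Coxeter variety $X^{\theta}$, for $\mathrm U(2\theta+1,\mathbb F_p)$ in the inert case and for $\mathrm{Sp}(2\theta,\mathbb F_p)$ in the ramified case. The group $J^{\circ}$ is transitive on the maximal chains $\Lambda_0\subset\ldots\subset\Lambda_{\tmax}$ of vertex lattices. We fix one such chain, and we let $K_{\theta}\subset J^{\circ}$ be the stabilizer of $\Lambda_{\theta}$.

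Let $\delta\in\{0,1\}$ in the inert case and $\delta\in\{0,2\}$ in the ramified case, with $\delta\leq\tmax$. Let $\rho_0$ be the trivial representation. For $\delta>0$, let $\rho_{\delta}$ be the cuspidal unipotent representation of $\mathrm{GU}(3,\mathbb F_p)$, resp. of $\mathrm{GSp}(4,\mathbb F_p)$, seen as a representation of $K_{\delta}$. The representations $\rho_{\delta,\alpha,\beta}$ of $K_{\theta}$ in its Harish-Chandra series are indexed by the bipartitions $(\alpha,\beta)$ of $\theta-\delta$, and they are self-dual. Our series $\delta=2$ is labelled $1$ in \cite{M4}. By \cite{Lus76}, \cite{M1} and \cite{M4}, we have
$$\rH_c^{\theta+i}(X^{\theta})=\bigoplus_{\delta\leq\theta-i}\rho_{\delta,(i),(1^{\theta-\delta-i})}\qquad(0\leq i\leq\theta),$$
and the other groups vanish. In the inert case, the Frobenius of $\mathbb F_{p^2}$ acts on the summand $\delta$ by $(-p)^{2i+\delta}$. In the ramified case, the Frobenius of $\mathbb F_p$ acts by $p^i$ if $\delta=0$ and by $-p^{i+1}$ if $\delta=2$. In all cases the weight is $2i+\delta$.

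Put $m=\tmax-\delta$ and $B_{\delta}:=K_{\delta}\cap\ldots\cap K_{\tmax}$. By \cite{Mor} and \cite{Lus95}, the Hecke algebra $\cH^{\delta}$ of $J^{\circ}$ with respect to $(B_{\delta},\rho_{\delta})$ is $\cH_m$. The part supported on $K_{\delta+i}$ is generated by the $T_r$ with $r\neq i$. The parameters are read in the finite reductive quotients, and they are as follows.
\begin{center}
\begin{tabular}{l|c|c|c|c}
 & $q$ & $q_0$ for $\delta=0$ & $q_0$ for $\delta>0$ & $q_{\infty}$\\ \hline
inert, $n$ odd & $p^2$ & $p^3$ & $p^5$ & $p$\\
inert, $n$ even & $p^2$ & $p^3$ & $p^5$ & $p^3$\\
ramified, $n$ odd & $p$ & $p$ & $p^3$ & $p$\\
ramified, $n$ even, $C$ not split & $p$ & $p$ & $p^3$ & $p^2$\\
ramified, $n$ even, $C$ split & $p$ & $p$ & $p^3$ & $1$
\end{tabular}
\end{center}
For a smooth representation $V$ we put $V^{\delta}:=\Hom_{B_{\delta}}(\rho_{\delta},V)$.

We filter $X^{\circ}$ by the dimension of the strata. The resulting homological spectral sequence has $E^1_{\theta,i}=\cind_{K_{\theta}}^{J^{\circ}}\rH^{\theta+i}_c(X^{\theta})^{\vee}$. Distinct pairs $(\delta,i)$ have distinct Frobenius eigenvalues. The first page is therefore a direct sum of complexes $P_{\bullet}^{\delta,i}$ with
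$$P_j^{\delta,i}=\cind_{K_{\delta+i+j}}^{J^{\circ}}\rho_{\delta,(i),(1^j)}\qquad(0\leq j\leq m-i),$$
and we have
\begin{equation}\label{spectral}
\rH_d(X^{\circ})\simeq\bigoplus_{2i+\delta+j=d}\rH_j(P^{\delta,i}_{\bullet}).\tag{$E$}
\end{equation}
The summand of index $(\delta,i,j)$ has weight $-(2i+\delta)$. Each $P_j^{\delta,i}$ is a direct summand of $\cind_{B_{\delta}}^{J^{\circ}}\rho_{\delta}$.

\begin{prop}\label{Cokernel}
We have $\rH_0(P_{\bullet}^{\delta,i})\simeq\cind_{B_{\delta}}^{J^{\circ}}(\rho_{\delta})\otimes_{\cH^{\delta}}M_i$.
\end{prop}

\begin{proof}
We omit the superscripts $\delta,i$. We must show that the cokernel of $(P_1)^{\delta}\to(P_0)^{\delta}$ is $M_i$. The module $(P_0)^{\delta}$ is generated by a vector $\eta$ subject to $T_r\eta=q_r\eta$ for $r\neq i$, which settles the case $i=m$.

For $i<m$, the differential is induced by the boundary map inside the closed stratum of dimension $\theta=\delta+i+1$. By Pieri's rule, this boundary map has the form
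$$\rho_{\delta,(i),(1)}\to\mathrm{Ind}_{K_{\theta-1}\cap K_{\theta}}^{K_{\theta}}\rho_{\delta,(i),\emptyset}=\rho_{\delta,(i+1),\emptyset}\oplus\rho_{\delta,(i,1),\emptyset}\oplus\rho_{\delta,(i),(1)},$$
where the middle term is absent if $i=0$. It is non-zero, because only bipartitions $(\alpha,\emptyset)$ occur in the cohomology of a closed stratum by the main theorems of \cite{M1} and \cite{M4}. So the cokernel is obtained by killing the irreducible summand of $\langle T_0,\ldots,T_i\rangle\eta$ labelled $((i),(1))$.

On the two other summands, $T_0$ and its conjugate $U_{i+1}$ act as $q_0$. Hence $(U_{i+1}-q_0)\eta$ lies in the summand to be killed. It is non-zero, since it involves the basis vector $T_i\cdots T_1T_0T_1\cdots T_i\eta$. It therefore generates this summand, and the cokernel is $M_i$.
\end{proof}

\begin{prop}\label{Exact}
For all $d$, the group $\rH_d(X^{\circ})$ is pure of weight $-d$. Equivalently, $\rH_j(P_{\bullet}^{\delta,i})=0$ for all $j>0$.
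\end{prop}

\begin{proof}
The equivalence follows from \eqref{spectral}. In the inert case, $X$ is a variety $X_{\leq w}$ at hyperspecial level with $w$ minuscule, and we apply Theorem A.

Assume that $E$ is ramified. By Dieudonn\'e theory, $X^{\circ}$ is the variety of self-dual lattices $L\subset C\otimes\breve{\mathbb Q}_p$ such that $L\cap\sigma(L)$ has colength at most $1$ in $L$, see \cite{RTW} Section 2 and \cite{GH}. This is a variety $X_{\leq w}$ for $G=\mathrm{SU}(C)$ and $b=1$, where $\cK$ is the stabilizer of a self-dual lattice $L_0$. A lattice $L\neq L_0$ of the Schubert variety is determined by an isotropic line of the quadratic space $L_0\otimes\mathbb F$, which gives $L+L_0$, and by a line in the plane $(L+L_0)/(L\cap L_0)$. The Schubert variety is thus obtained from a $\mathbb P^1$-bundle over a smooth quadric of dimension $n-2$ by contracting a section.

Let $b_d$ be the Betti numbers of this quadric. By the decomposition theorem, the stalk of the intersection complex at $L_0$ has dimension $b_d-b_{d-2}$ in degree $d\leq n-2$, and it vanishes in higher degrees. If $n$ is odd, we find $\cA_w=\Ql$, and Theorem A applies. If $n$ is even, the cone of $\Ql\to\cA_w$ lies in degree $n-2$ and has discrete support. Then $\rH_d(X^{\circ})$ is a quotient of $\rH_d(X^{\circ},\cA_w)$ for $d\neq n-1$. It remains to prove that $\rH_{n-1}(X^{\circ})=0$.

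If $C$ is not split, this is clear because $2\tmax=n-2$. If $C$ is split, take $\delta=0$ and $m=n/2$. By \eqref{spectral}, the group in question is the kernel of $P_1^{0,m-1}\to P_0^{0,m-1}$. Here $B_0$ is an Iwahori subgroup, so by \cite{Bor} we may pass to the corresponding projective $\cH^0$-modules. The restriction of a principal series module to a finite parabolic subalgebra is a multiple of the regular module, as one sees by deforming the parameters to $1$. Hence the spaces of homomorphisms from our two modules to a principal series have dimensions $\dim((m-1),(1))=m$ and $|W_m|/(2|W_{m-1}|)=m$. The two modules thus have the same rank over the center. The cokernel $M_{m-1}$ is a torsion module over the center. The kernel is therefore a torsion submodule of a projective module, so it is zero.
\end{proof}

\section{The cohomology of the supersingular locus of the $\mathrm{GU}(1,n-1)$ Shimura variety}

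Let $\mathbb G$ be the group of similitudes of a hermitian space of signature $(1,n-1)$ over an imaginary quadratic field in which $p$ is inert or ramified. The level at $p$ is the stabilizer of a self-dual lattice. By \cite{RZ} Theorem 6.30, the supersingular locus $\mathcal S^{\mathrm{ss}}$ has a uniformization \eqref{unif} by a variety $X$ as in Section \ref{Section5}.

\begin{proof}[Proof of Theorem C]
Statement (1) follows from \eqref{spectral} and from Propositions \ref{Cokernel} and \ref{Exact}, by compact induction from $J^{\circ}$ to $J$. In particular $\rH_d(X)$ is finitely generated and pure, so the argument of Section \ref{Section3} applies.

The complex $\cind_{J^{\circ}}^JP_{\bullet}^{\delta,i}$ is a projective resolution of the summand of index $(\delta,i)$. The exact functor $V\mapsto V^{\delta}$ turns $P_{\bullet}^{\delta,i}$ into a projective resolution of $M_i$. Mapping the first resolution to $\Pi_p$, or the second to $\Pi_p^{\delta}$, gives the same complex of finite-dimensional spaces
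\begin{equation}\label{complex}
\Hom_{K_{\delta+i}}(\rho_{\delta,(i),\emptyset},\Pi_p)\to\ldots\to\Hom_{K_{\tmax}}(\rho_{\delta,(i),(1^{m-i})},\Pi_p).\tag{$F$}
\end{equation}
The Ext groups over $J$ and over $\cH^{\delta}$ therefore agree, which proves (2).

According to the table, the condition $u\geq q$ fails only in the last row with $\delta=0$. The condition $v\geq1$ fails only in the fourth row with $\delta=0$. Thus (3) follows from Theorem \ref{Summand} and Corollary \ref{Tempered}.
\end{proof}

The module $\Pi_p^{\delta}$ is semisimple, because $\Pi_p$ is unitary up to a twist. It is tempered when $\Pi_p$ is essentially tempered \cite{BHK}. Since $2i+\delta+(m-i)=\tmax+i$, we obtain the following.

\begin{corol}
Assume that $p$ is inert or that $n$ is odd, and let $\Pi\in\cA_{\xi}(I)$ with $\Pi_p$ essentially tempered. Then $\Pi$ does not contribute to $\rH^d(\mathcal S^{\mathrm{ss}},\mathcal L_{\xi})$ for $d<\tmax$. For $d=\tmax+i$, it contributes one copy of $\Pi^p$ for each $\delta$ and each irreducible summand of $\Pi_p^{\delta}$ of the form $\mathrm{St}_{m-i}(\chi)$. On this copy, $\Fr$ has weight $2i+\delta$.
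\end{corol}

\begin{rks}
\begin{enumerate}[label={--},noitemsep,topsep=0pt]
\item By \eqref{complex}, the module $\mathrm{St}_k(\chi)$ contains the $\cH_f$-module $((i),(1^k))$. The latter occurs once in $\chi\rtimes\mathrm{St}_k$ by Pieri's rule, so this property characterizes $\mathrm{St}_k(\chi)$.
\item Let $p$ be ramified, $n$ even and $\delta=0$. If $C$ is not split, the multiplicity spaces are given by Theorem \ref{Summand} (1). If $C$ is split, they are the cohomology groups of \eqref{complex}.
\item Let $p$ be inert and $n=3$ or $4$. For $\delta=0$ we have $m=1$. The module $M_0$ detects the unramified characters in $\rH^0$ and their products with the Steinberg representation in $\rH^1$, and $M_1$ detects the $K_1$-fixed vectors in $\rH^2$. The series $\delta=1$ adds the supercuspidal representations containing $\rho_1$ to $\rH^1$. This is the result of \cite{M2}.
\end{enumerate}
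\end{rks}

\renewcommand{\refname}{Bibliography}
\begin{thebibliography}{99}\small
\bibitem{Ber} V. Berkovich, \emph{Vanishing cycles for formal schemes II}, Invent. Math. 125 (1996).
\bibitem{BS} B. Bhatt, P. Scholze, \emph{Projectivity of the Witt vector affine Grassmannian}, Invent. Math. 209 (2017).
\bibitem{Bor} A. Borel, \emph{Admissible representations of a semi-simple group over a local field with vectors fixed under an Iwahori subgroup}, Invent. Math. 35 (1976).
\bibitem{Boy} P. Boyer, \emph{Monodromie du faisceau pervers des cycles \'evanescents de quelques vari\'et\'es de Shimura simples}, Invent. Math. 177 (2009).
\bibitem{BHK} C. Bushnell, G. Henniart, P. Kutzko, \emph{Types and explicit Plancherel formul\ae\ for reductive $p$-adic groups}, Clay Math. Proc. 13 (2011).
\bibitem{DL} P. Deligne, G. Lusztig, \emph{Representations of reductive groups over finite fields}, Ann. of Math. 103 (1976).
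\bibitem{Deo} V. Deodhar, \emph{On some geometric aspects of Bruhat orderings I}, Invent. Math. 79 (1985).
\bibitem{DMR} F. Digne, J. Michel, R. Rouquier, \emph{Cohomologie des vari\'et\'es de Deligne-Lusztig}, Adv. Math. 209 (2007).
\bibitem{Dud} O. Dudas, \emph{Quotient of Deligne-Lusztig varieties}, J. Algebra 381 (2013).
\bibitem{Far} L. Fargues, \emph{Cohomologie des espaces de modules de groupes $p$-divisibles et correspondances de Langlands locales}, Ast\'erisque 291 (2004).
\bibitem{GKM} M. Goresky, R. Kottwitz, R. MacPherson, \emph{Purity of equivalued affine Springer fibers}, Represent. Theory 10 (2006).
\bibitem{GH} U. G\"ortz, X. He, \emph{Basic loci of Coxeter type in Shimura varieties}, Camb. J. Math. 3 (2015).
\bibitem{HV} P. Hamacher, E. Viehmann, \emph{Finiteness properties of affine Deligne-Lusztig varieties}, Doc. Math. 25 (2020).
\bibitem{He} X. He, \emph{Geometric and homological properties of affine Deligne-Lusztig varieties}, Ann. of Math. 179 (2014).
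\bibitem{HN} X. He, S. Nie, \emph{Minimal length elements of extended affine Weyl groups}, Compos. Math. 150 (2014).
\bibitem{HZZ} X. He, R. Zhou, Y. Zhu, \emph{Stabilizers of irreducible components of affine Deligne-Lusztig varieties}, arXiv:2109.02594.
\bibitem{Kat} S. Kato, \emph{Irreducibility of principal series representations for Hecke algebras of affine type}, J. Fac. Sci. Univ. Tokyo 28 (1981).
\bibitem{Kret} A. Kret, \emph{The basic stratum of some simple Shimura varieties}, arXiv:1111.6830, and \emph{Combinatorics of the basic stratum}, arXiv:1211.3323.
\bibitem{Lus76} G. Lusztig, \emph{Coxeter orbits and eigenspaces of Frobenius}, Invent. Math. 38 (1976).
\bibitem{Lus78} G. Lusztig, \emph{Representations of finite Chevalley groups}, CBMS Regional Conf. Ser. 39 (1978).
\bibitem{Lus84} G. Lusztig, \emph{Characters of reductive groups over a finite field}, Ann. of Math. Studies 107 (1984).
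\bibitem{Lus89} G. Lusztig, \emph{Affine Hecke algebras and their graded version}, J. Amer. Math. Soc. 2 (1989).
\bibitem{Lus95} G. Lusztig, \emph{Classification of unipotent representations of simple $p$-adic groups}, IMRN (1995), and part II, Represent. Theory 6 (2002).
\bibitem{Lus98} G. Lusztig, \emph{Homology bases arising from reductive groups over a finite field}, in Algebraic groups and their representations, Kluwer (1998).
\bibitem{Mor} L. Morris, \emph{Tamely ramified intertwining algebras}, Invent. Math. 114 (1993).
\bibitem{MP} A. Moy, G. Prasad, \emph{Jacquet functors and unrefined minimal $K$-types}, Comment. Math. Helv. 71 (1996).
\bibitem{M1} J. Muller, \emph{Cohomology of the Bruhat-Tits strata in the unramified unitary Rapoport-Zink space of signature $(1,n-1)$}, arXiv:2110.00614.
\bibitem{M2} J. Muller, \emph{On the cohomology of the basic unramified PEL unitary Rapoport-Zink space of signature $(1,n-1)$}, arXiv:2201.10229.
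\bibitem{M3} J. Muller, \emph{On the cohomology of the ramified PEL unitary Rapoport-Zink space of signature $(1,n-1)$}, arXiv:2212.09922.
\bibitem{M4} J. Muller, \emph{Cohomology of the Bruhat-Tits strata in the supersingular locus of the $\mathrm{GU}(1,n-1)$ Shimura variety at a ramified prime}, arXiv:2407.14012.
\bibitem{Nie} S. Nie, \emph{Irreducible components of affine Deligne-Lusztig varieties}, Camb. J. Math. 10 (2022).
\bibitem{Opd} E. Opdam, \emph{On the spectral decomposition of affine Hecke algebras}, J. Inst. Math. Jussieu 3 (2004).
\bibitem{OS} E. Opdam, M. Solleveld, \emph{Homological algebra for affine Hecke algebras}, Adv. Math. 220 (2009).
\bibitem{RTW} M. Rapoport, U. Terstiege, S. Wilson, \emph{The supersingular locus of the Shimura variety for $\mathrm{GU}(1,n-1)$ over a ramified prime}, Math. Z. 276 (2014).
\bibitem{RZ} M. Rapoport, T. Zink, \emph{Period spaces for $p$-divisible groups}, Ann. of Math. Studies 141 (1996).
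\bibitem{Rod} F. Rodier, \emph{D\'ecomposition de la s\'erie principale des groupes r\'eductifs $p$-adiques}, Lecture Notes in Math. 880 (1981).
\bibitem{Sah} S. Sahi, \emph{Nonsymmetric Koornwinder polynomials and duality}, Ann. of Math. 150 (1999).
\bibitem{VW} I. Vollaard, T. Wedhorn, \emph{The supersingular locus of the Shimura variety of $\mathrm{GU}(1,n-1)$ II}, Invent. Math. 184 (2011).
\bibitem{XZ} L. Xiao, X. Zhu, \emph{Cycles on Shimura varieties via geometric Satake}, arXiv:1707.05700.
\bibitem{ZZ} R. Zhou, Y. Zhu, \emph{Twisted orbital integrals and irreducible components of affine Deligne-Lusztig varieties}, Camb. J. Math. 8 (2020).
\bibitem{Zhu17} X. Zhu, \emph{Affine Grassmannians and the geometric Satake in mixed characteristic}, Ann. of Math. 185 (2017).
\bibitem{Zhu25} X. Zhu, \emph{Tame categorical local Langlands correspondence}, arXiv:2504.07482.
\end{thebibliography}

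\end{document}
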